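\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def \bR {\mathbb{R}}
\def \bS {\mathbb{S}}
\def \bF {\mathbb{F}}
\def \cA {\mathcal{A}}
\def \cB {\mathcal{B}}
\def \cP {\mathcal{P}}
\def \ep {\varepsilon}
\def \dt {\delta}
\def \vr {\varrho}
\def \bnu {\boldsymbol{\nu}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{A flexibility theorem for time-slices of Ricci flows\\ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

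\begin{document}
\maketitle

\begin{abstract}
We prove a flexibility theorem for the Riemannian distance on a time-slice of a noncollapsed Ricci flow. If $n\ge4$, then every smooth ball in $\bR^{n-2}$, with its path metric, is a Gromov--Hausdorff limit of final time-slices of Ricci flows on $\bS^n\times[-1,0]$ with positive scalar curvature and uniformly bounded entropy. There are two applications: (1) in every dimension $n\ge4$, time-slices of noncollapsed Ricci flows are not Gromov--Hausdorff precompact, even under a diameter bound; (2) if $n\ge6$, then every closed simply connected Riemannian manifold, of any dimension, is a limit of such time-slices. In particular, volume convergence and Gromov--Hausdorff $\ep$-regularity both fail for the Ricci flow.
\end{abstract}

\section{Introduction}

A Ricci flow $(M^n,g_t)_{t\in[-T,0]}$ on a closed manifold is called \emph{$Y$-noncollapsed} if Perelman's entropy satisfies $\bnu(g_t)\ge-Y$ for all $t$. By Bamler's work \cite{Bam20a,Bam20b,Bam23}, such flows have a compactness and partial regularity theory parallel to that of noncollapsed Einstein manifolds. That theory, however, compares two points $(x,0)$ and $(y,0)$ through their conjugate heat kernels, that is, through the Wasserstein distance
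\[
D_\tau(x,y):=d_{W_1}^{g_{-\tau}}\big(\nu_{x,0;-\tau},\nu_{y,0;-\tau}\big)\le d_{g_0}(x,y),\qquad 0<\tau\le T.
\]
It gives no Gromov--Hausdorff convergence for the time-slices themselves.

In this paper, we ask how much can be read off from the Riemannian geometry of one time-slice. Its volume carries a great deal of information. Wang-Wang \cite{WW25} proved a volume gap theorem for Ricci shrinkers. Wang-Zhang \cite{WZ26} extended it to metric solitons and deduced the following $\ep$-regularity theorem.

\begin{Theorem}[{\cite[Theorem 1.4]{WZ26}}]\label{thm WZ}
Let $(M^n,g_t)_{t\in[-r^2,0]}$ be a complete Ricci flow with bounded curvature, and suppose $R\le R_0/|t|$ on $B_{g_0}(x,r)\times[-r^2,0)$. If $|B_{g_0}(x,s)|\ge(1-\dt)\omega_ns^n$ for all $s\le r$, where $\dt=\dt(n,R_0)>0$, then the curvature radius at $(x,0)$ is at least $\dt r$.
\end{Theorem}

For Einstein manifolds, an almost Euclidean volume is equivalent to Gromov--Hausdorff closeness to a Euclidean ball \cite{Col97,CC97}. Shrinkers also satisfy a Gromov--Hausdorff gap theorem; see Li-Wang \cite{LW20}, Li-Li-Wang \cite{LLW21}, and Chan-Zhang \cite[Theorem 1.1]{CZ26}. This suggests three questions about general noncollapsed Ricci flows.
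\begin{enumerate}[(Q1)]
\item Are the time-slices precompact in the Gromov--Hausdorff topology?
\item Does a bound on $D_\tau$ give a bound on $d_{g_0}$?
\item Does a ball that is Gromov--Hausdorff close to a Euclidean ball have almost Euclidean volume, or bounded curvature?
\end{enumerate}

Time-slices have been studied under various additional hypotheses. When the scalar curvature is bounded, distance distortion estimates and Gromov--Hausdorff compactness are due to Bamler-Zhang \cite{BZ17}, Bamler \cite{Bam18}, and Chen-Wang \cite{CW20}. The type-I hypothesis in Theorem \ref{thm WZ} likewise serves to compare distances at different times. In dimension three, Fang-Li \cite{FL25b} proved Perelman's bounded diameter conjecture, and Li \cite{Li26} studied the convergence of time-slices of singular flows. For K\"ahler-Ricci flows, see Li-Zhang \cite{LZ26}. In the general case, Fang-Li \cite{FL25a} obtained Gromov--Hausdorff compactness for a space-time distance built from $D_\tau$, and pointed out the lack of distance comparability as the obstacle to treating individual time-slices.

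We show that the answers to (Q1) and (Q2) are negative for $n\ge4$, and that the answer to (Q3) is negative for $n\ge6$. For a smoothly embedded closed $k$-ball $\Omega\subset\bR^k$, let $d_\Omega$ be its path metric and let $\diam_{\bR^k}\Omega$ be its diameter as a subset of $\bR^k$.

\begin{Theorem}\label{thm main}
For each $n\ge4$ there is a $Y=Y(n)$ with the following property. Let $\Omega\subset\bR^{n-2}$ be a smoothly embedded closed $(n-2)$-ball and let $T>0$. Then there are Ricci flows $(\bS^n,g^i_t)_{t\in[-T,0]}$ such that
\begin{enumerate}[(a)]
\item each flow is $Y$-noncollapsed and has positive scalar curvature;
\item $(\bS^n,g^i_0)\to(\Omega,d_\Omega)$ in the Gromov--Hausdorff sense;
\item $|\bS^n|_{g^i_0}\to0$ and $\min R_{g^i_0}\to+\infty$;
\item $\displaystyle\limsup_{i\to\infty}\,\sup_{x,y}D^i_\tau(x,y)\le\diam_{\bR^{n-2}}\Omega$ for every $\tau\in(0,T]$.
\end{enumerate}
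\end{Theorem}

No convexity of $\Omega$ is assumed. It may be a comb or a long spiral, and this freedom leads to the next result.

\begin{Theorem}\label{thm universal}
Let $X$ be either
\begin{enumerate}[(i)]
\item a finite metric tree, with $n\ge4$; or
\item a closed simply connected Riemannian manifold of any dimension, with $n\ge6$.
\end{enumerate}
Then there are Ricci flows $(\bS^n,g^i_t)_{t\in[-i,0]}$ satisfying (a) and (c) of Theorem \ref{thm main}, such that $(\bS^n,g^i_0)\to X$ in the Gromov--Hausdorff sense and $\sup_{x,y}D^i_\tau(x,y)\to0$ for every $\tau>0$.
\end{Theorem}

\begin{Corollary}\label{cor}
Let $Y=Y(n)$ be as above.
\begin{enumerate}[(a)]
\item If $n\ge4$, there are $Y$-noncollapsed Ricci flows on $\bS^n\times[-1,0]$ with $\diam(g^i_0)\le3$ such that no subsequence of $(\bS^n,g^i_0)$ converges in the Gromov--Hausdorff sense.
\item If $n\ge4$, there are $Y$-noncollapsed Ricci flows on $\bS^n\times[-1,0]$ with $\diam(g^i_0)\to\infty$ and $\sup_{x,y}D^i_\tau(x,y)\to0$ for every $\tau\in(0,1]$.
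\item If $n\ge6$ and $\dt>0$, there is a $Y$-noncollapsed Ricci flow on $\bS^n\times[-\dt^{-1},0]$ such that every ball $B_{g_0}(x,\dt^{-1})$ is within Gromov--Hausdorff distance $\dt$ of the ball of radius $\dt^{-1}$ in $\bR^n$, whereas $|\bS^n|_{g_0}<\dt$ and $R_{g_0}>\dt^{-1}$ everywhere.
\end{enumerate}
\end{Corollary}

\begin{Remark}
\begin{enumerate}[(1)]
\item In Theorem \ref{thm universal}, the whole final slice shrinks to a point in the space-time distance of \cite{FL25a}, while its Riemannian distance converges to a prescribed limit.
\item In our examples the diameters of the early time-slices tend to infinity and the final volumes tend to zero. We do not decide whether the diameter of one fixed closed flow stays bounded up to its first singular time when $n\ge4$. Nor do we decide (Q1) under a lower bound on the final volume, or (Q3) when $n=4,5$.
\end{enumerate}
\end{Remark}

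Let us describe the construction. Our flows are $O(3)$-invariant, with orbits of radius $\psi$. They resemble $\bS^2\times\bR^{n-2}$ except near the axis $\{\psi=0\}$, where they are closed off by a cap of size $\ep$ modeled on the product of the Bryant soliton with $\bR^{n-3}$. The function $u=\psi^2/2+t$ predicts the time at which an orbit shrinks to a point, like the arrival time in mean curvature flow. It almost solves the heat equation. We can therefore arrange that $u\approx\ep p(z,t)$, where $z$ is a map to $\bR^{n-2}$ and $p$ is a caloric function with almost arbitrary final values. The cap then sweeps along the level sets of $p$ at speed of order $\ep^{-1}$, and leaves behind a thin $\bS^2$-fibration over $\{p(\cdot,0)\ge0\}$.

The crucial point is that no singularity forms on the way, although no positivity condition on the curvature operator is available. We prove this by a continuity and blow-up argument in the style of Perelman \cite{Per02}. To split the blow-up limits we use the Anderson--Chow estimate \cite{AC05} for the Lichnerowicz equation, which is also a key tool in Brendle's symmetry theorems \cite{Bre13,Bre20}. Bryant caps moving into an almost cylindrical region are familiar from the rotationally symmetric degenerate neckpinches of Angenent-Isenberg-Knopf \cite{AIK15}. In that setting the base is one-dimensional, so the phenomenon studied here cannot be seen.

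\section{Preliminaries}

Throughout, $n=k+2$ with $k\ge2$, and $\Box=\partial_t-\Delta$.

\subsection{Heat equations and ancient solutions}

Along a Ricci flow, every smooth function $v$ satisfies
\begin{equation}\label{eq Bochner}
\Box|\nabla v|\le|\nabla\Box v|\quad\text{where }\nabla v\ne0.
\end{equation}
If $\Box y=0$, then $S=\nabla^2y$ solves the Lichnerowicz heat equation. Hence, where $S\ne0$,
\begin{equation}\label{eq Lich}
\Box|S|\le\frac{2R_{ikjl}S_{ij}S_{kl}}{|S|}\le2\lambda|S|,
\end{equation}
where $R_{ijij}$ is the sectional curvature and $\lambda$ is the maximum of $R_{ikjl}S_{ij}S_{kl}$ over all unit symmetric $2$-tensors.

On a closed flow, $D_\tau$ is nonincreasing in $\tau$. Moreover, for every $x$ and $\tau$ there is a point $x'$ with
\begin{equation}\label{eq center}
\int d^2_{g_{-\tau}}(x',\cdot)\,d\nu_{x,0;-\tau}\le H_n\tau,\qquad H_n=\tfrac{(n-1)\pi^2}{2}+4;
\end{equation}
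see \cite[Lemma 2.7, Proposition 3.12]{Bam20a}. By \cite{Per02}, $\bnu(g_t)$ is nondecreasing, and a lower bound on it implies $\kappa$-noncollapsing at all scales.

\begin{Theorem}[\cite{Che09}, \cite{Bre20}]\label{thm Brendle}
A complete, noncompact, nonflat, three-dimensional ancient Ricci flow, which has bounded curvature and is $\kappa$-noncollapsed at all scales, is either a quotient of the shrinking cylinder or, up to scaling, the Bryant soliton.
\end{Theorem}

Here \cite{Che09} supplies the nonnegativity of the curvature assumed in \cite{Bre20}. We also need a simple Liouville lemma.

\begin{Lemma}\label{lem Liouville}
Let $(M,g_t)_{t\le0}$ be a complete ancient Ricci flow with bounded curvature, and let $\vr\ge1$ be a function on space-time. Let $Q$ be continuous, and smooth where it is positive. Suppose that $Q\le C\vr^{-\gamma}$ and
\[
\Box Q\le\langle Z,\nabla Q\rangle-c\vr^{-2}Q\quad\text{on }\{Q>0\},
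\]
where $c,\gamma>0$ and $Z$ is a bounded vector field. Then $Q\le0$.
\end{Lemma}

\begin{proof}
Fix $\theta>0$. On $\{Q>\theta\}$ the function $\vr$ is bounded, so $\Box(Q-\theta)\le\langle Z,\nabla Q\rangle-c_\theta(Q-\theta)$ there, with $c_\theta>0$. The maximum principle for bounded subsolutions gives $Q(\cdot,t)-\theta\le Ce^{-c_\theta(t-s)}$ for $s<t$. Let $s\to-\infty$ and then $\theta\to0$.
\end{proof}

\subsection{$O(3)$-invariant Ricci flows}

Let $O(3)$ act on the second factor of $\bR^k\times\bR^3$, and let $g_t$ be an invariant Ricci flow on a closed invariant hypersurface $M$. The orbits are round spheres of radius $\psi\ge0$. Away from the axis $\{\psi=0\}$ we have
\[
g=h+\psi^2g_{\bS^2},
\]
where $h$ is a metric on the $k$-dimensional orbit space. The curvature consists of the horizontal part $\Rm_h$, the mixed part $N$, and the vertical part $L$:
\[
N=-\frac{\nabla_h^2\psi}{\psi},\qquad L=\frac{1-w}{\psi^2},\qquad\text{where } w:=|\nabla\psi|^2 .
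\]
The horizontal spaces are tangent to the fixed sets of the conjugates of $O(2)$. These sets are smooth and totally geodesic, so $|\Rm_h|$ extends continuously to the axis. The Killing fields $V_1,V_2,V_3$ of the standard generators satisfy $\sum|V_a|^2=2\psi^2$.

The Ricci flow equation gives $\partial_t\psi=\Delta_h\psi-(1-w)/\psi$. Since $\Delta\psi=\Delta_h\psi+2w/\psi$, we obtain
\begin{equation}\label{eq psi}
\Box\psi^2=-2-4w .
\end{equation}
In particular, $w$ is smooth on $M$. Setting $u:=\psi^2/2+t$, we have
\begin{equation}\label{eq u}
\Box u=-2w,\qquad w=\frac{|\nabla u|^2}{\psi^2},\qquad N=\frac{d\psi\otimes d\psi-\nabla_h^2u}{\psi^2}.
\end{equation}

Let $y$ be an invariant solution of $\Box y=0$. Its Hessian $S$ has a horizontal block $a$ and a vertical block $b\,g$, where $b=\langle\nabla y,\nabla u\rangle/\psi^2$. Thus
\[
R_{ikjl}S_{ij}S_{kl}=(\Rm_h)_{ikjl}a_{ij}a_{kl}+4b\langle N,a\rangle+2Lb^2,
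\]
and \eqref{eq Lich} yields
\begin{equation}\label{eq S}
\Box|S|\le2|\Rm_h||S|+8|N||S|+4|L||b|.
\end{equation}
The bounds that we derive from \eqref{eq S} extend to the axis by continuity.

\subsection{The Bryant soliton}

The three-dimensional Bryant soliton is $\cB=(\bR^3,\varphi(r)^{-1}dr^2+r^2g_{\bS^2})$. It has positive sectional curvature. With a suitable normalization, $\varphi(r)=r^{-2}+O(r^{-4})$ as $r\to\infty$, and this expansion may be differentiated; see \cite{Bry05} and \cite[Appendix C]{ACK12}. Let $\cB_q$ be $\cB$ with all lengths multiplied by $q>0$. Its warping function $\psi$ satisfies
\begin{equation}\label{eq Bryant}
\psi|\nabla\psi|\to q,\qquad\psi^2L\to1,\qquad\psi^2N\to0,\qquad R^{-3}|\nabla R|^2\to0\qquad\text{at infinity.}
\end{equation}

The manifold $\cB$ is isometric to the graph of $\xi\mapsto F(|\xi|)$ over $\bR^3$, where $F(0)=0$ and $F'=\sqrt{(1-\varphi)/\varphi}$. The function $F$ extends to a smooth even function, and $C^{-1}r\le F'(r)\le Cr$. For $E(r):=r^2/2-F(r)$ we have
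\begin{equation}\label{eq E}
|E(r)|\le C\log(2+r),\qquad|E^{(j)}(r)|\le C_j(1+r)^{-j}\quad(j\ge1).
\end{equation}

For $\alpha>0$ and any metric with $R>0$, define
\[
\cA:=(1+\alpha)\frac{2|\Ric|^2}{R}-\alpha(1+\alpha)\frac{|\nabla R|^2}{R^2}-2\lambda .
\]
Along a Ricci flow, $\Box R^{1+\alpha}=(\cA+2\lambda)R^{1+\alpha}$. The next lemma is a strict form of the Anderson--Chow inequality on our two models.

\begin{Lemma}\label{lem AC}
There are $\alpha\in(0,\frac14)$ and $\eta>0$ such that $\cA\ge2\eta R$ on $\bS^2\times\bR^k$ and on every $\cB_q\times\bR^{k-1}$.
\end{Lemma}

\begin{proof}
On the cylinder, $\lambda=L$ and $\cA=\alpha R$. Flat factors and scaling do not affect the claim, so it remains to consider $\cB$, where $N$ is the radial sectional curvature.

We first check that $N<L$ away from the tip. Write $\Ric=\nabla^2f$, and let a prime denote the derivative in arclength from the tip. Then $f''=2N>0$, so $f'>0$. We have $L'=-2(\psi'/\psi)(L-N)$ and $(2L+4N)'=R'=-4Nf'$. These combine to give $(\psi^3(L-N))'=\psi^3Nf'>0$, as required.

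The number $\lambda$ is the positive root of $\lambda(\lambda-L)=2N^2$. On the other hand, $\mu:=|\Ric|^2/R=L+3N^2/(L+2N)$ satisfies
\[
\mu(\mu-L)-2N^2=\frac{N^2(L-N)^2}{(L+2N)^2}.
\]
Hence $\mu\ge\lambda$, with strict inequality away from the tip. Since $\mu\ge R/3$,
\[
\cA\ge2(\mu-\lambda)+\alpha R\Big(\frac23-\frac54\,\frac{|\nabla R|^2}{R^3}\Big).
\]
The last bracket is at least $\frac13$ outside a compact set which avoids the tip. On that compact set, $\mu-\lambda\ge cR$ and the bracket is bounded. It suffices to take $\alpha$ small.
\end{proof}

We fix $\alpha$ and $\eta$ from now on.

\section{Ricci flows with a prescribed moving cap}

Let $p_0\in C^\infty(\bR^k)$ be equal to $-|\zeta|$ outside a ball, and set
\[
p(\cdot,t):=e^{(t+1)\Delta}p_0\quad(-1\le t\le0),\qquad P:=p(\cdot,0).
\]
All derivatives of $p$ of positive order are bounded, and $|\nabla p(\zeta,t)|\to1$ as $|\zeta|\to\infty$, uniformly in $t$. We call $p$ \emph{admissible} if $\{P\ge0\}$ is nonempty and connected and $\nabla P\ne0$ on $\{P\le0\}$. In this section we fix an admissible $p$, and constants $0<q_-\le1\le q_+$ with
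\begin{equation}\label{eq q}
|\nabla p|\le q_+\ \text{ everywhere},\qquad|\nabla P|\ge2q_-\ \text{ on }\{P\le0\}.
\end{equation}
Constants $C$ may depend on $n$ and $p$, but never on $\ep$.

For small $\ep>0$, let $M=M_\ep$ be the hypersurface
\[
M_\ep:=\{(\zeta,\xi)\in\bR^k\times\bR^3:\Phi(\zeta,\xi)=1\},\qquad\Phi:=\ep^2F(|\xi|/\ep)-\ep p_0(\zeta).
\]
It projects onto the ball $\{|\zeta|\le\ep^{-1}\}$, the fibers are single orbits, and it is diffeomorphic to $\bS^n$. Let $g_t$ be the Ricci flow such that $g_{-1}$ is the induced metric. Let $z=(z_1,\dots,z_k)$ solve $\Box z=0$ with $z(\cdot,-1)=\zeta$. By \eqref{eq Bochner}, $|\nabla(e\cdot z)|\le1$ for each unit vector $e$. Hence
\begin{equation}\label{eq Lip}
z(\cdot,t):(M,g_t)\to\bR^k\ \text{ is $1$-Lipschitz.}
\end{equation}
Define
\[
G_{ij}:=\langle\nabla z_i,\nabla z_j\rangle,\qquad v:=u-\ep p(z,t),\qquad\vr:=(\psi^2+\ep^2)^{1/2}.
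\]
By \eqref{eq psi}, $\vr\le C$ as long as the flow exists. We shall prove two groups of estimates:
\begin{gather}
|\nabla^j\Rm|\le C_j\vr^{-2-j},\qquad|\nabla^{j+1}z|\le C_j\vr^{-j},\qquad|\nabla^{j+1}u|\le C_j\ep\vr^{-j}\qquad(j\ge0),\label{est1}\\
|\nabla^2z|\le C\ep\vr^{-2},\qquad|G-I|\le C\ep^2\vr^{-2},\qquad|\nabla v|\le C\ep^2\vr^{-1},\qquad|v|\le C\ep^{3/2}.\label{est2}
\end{gather}

\begin{Definition}\label{def standard}
Let $\ep_i\to0$, and let $(x_i,t_i)$ be a space-time point of the flow on $M_{\ep_i}$. Put $\psi_i=\psi(x_i,t_i)$. We call the sequence \emph{standard} if one of the following holds.
\begin{enumerate}[(i)]
\item $\psi_i/\ep_i\to\infty$ and $|\nabla u|(x_i,t_i)\le(q_++o(1))\ep_i$. The pointed slices $(M,\psi_i^{-2}g_{t_i},x_i)$ converge smoothly to the product of a surface of curvature $1$ with $\bR^k$, and $(z-z(x_i,t_i))/\psi_i$ converges to the projection onto $\bR^k$.
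\item $\psi_i/\ep_i$ is bounded. The pointed slices $(M,\ep_i^{-2}g_{t_i},x_i)$ converge smoothly to $\cB_q\times\bR^{k-1}$ for some $q\in[q_-,q_+]$, and $\psi^2/\ep_i^2$ converges to the square of the warping function. After rotations of $\bR^k$, the last $k-1$ components of $(z-z(x_i,t_i))/\ep_i$ converge to the projection onto $\bR^{k-1}$.
\end{enumerate}
\end{Definition}

The goal of this section is the following theorem.

\begin{Theorem}\label{thm flow}
If $\ep$ is small, then the flow exists on $[-1,0]$, is $Y(n)$-noncollapsed, and satisfies $R\ge C^{-1}\vr^{-2}$, \eqref{est1}, and \eqref{est2}. If $\ep_i\to0$, then every sequence $(x_i,t_i)\in M_{\ep_i}\times[-1,0]$ has a standard subsequence.
\end{Theorem}

\subsection{The initial metrics}

\begin{Lemma}\label{lem initial}
\begin{enumerate}[(a)]
\item The estimates \eqref{est1} and \eqref{est2} hold at $t=-1$.
\item If $\ep_i\to0$, every sequence $(x_i,-1)$ has a standard subsequence, with $q=1$ in case (ii).
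\item If $\ep$ is small, then $\bnu(g_{-1})\ge-Y(n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) On $M$ we have $\psi=|\xi|$. The derivative of $\Phi$ in $\xi$ has length $\ep F'(\psi/\ep)$, which is comparable to $\psi$. The derivative in $\zeta$ has length $\ep|\nabla p_0|\le C\ep$. This length equals $\ep$ where $\psi$ is small, because $|\zeta|$ is large there. Together with \eqref{eq E}, this gives
\[
C^{-1}\vr\le|D\Phi|\le C\vr,\qquad|D^j\Phi|\le C_j\vr^{2-j}\quad(j\ge2).
\]
So the second fundamental form satisfies $|\nabla^jA|\le C_j\vr^{-1-j}$, and the first $k$ components $\mathbf n_i$ of the unit normal are $O(\ep/\vr)$. The bounds on $\Rm$, $z$, and $G$ follow, since $\nabla^2z_i=\pm\mathbf n_iA$ and $G_{ij}=\dt_{ij}-\mathbf n_i\mathbf n_j$. Finally, $v=\ep^2E(|\xi|/\ep)$ at $t=-1$, so \eqref{eq E} gives the bounds on $v$ and on $u=\ep p_0(z)+v$.

(b) Let $x_i=(\zeta_i,\xi_i)$, and rescale the ambient space about $(\zeta_i,0)$. If $\psi_i/\ep_i\to\infty$, then at scale $\psi_i$ the hypersurfaces converge to $\{|\xi|=1\}$, and the bound on $\nabla u$ follows from \eqref{est2}. If $\psi_i/\ep_i$ is bounded, then $|\zeta_i|\to\infty$. Rotate $\zeta_i$ onto the first axis. At scale $\ep_i$ the hypersurfaces then subconverge to $\{F(|\xi|)+\zeta_1=\mathrm{const}\}$, which is $\cB\times\bR^{k-1}$.

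(c) On the first limit in (b), the mean curvature satisfies $H^2=2R$. On the second, $0<N\le L$ gives $H^2\le9L\le\frac92R$. Hence $H^2\le5R$ on $M_\ep$ if $\ep$ is small. The Michael--Simon inequality \cite{MS73} now gives
\[
\|\phi\|^2_{2n/(n-2)}\le C(n)\,\mathcal F,\qquad\mathcal F:=\int\big(4|\nabla\phi|^2+R\phi^2\big).
\]
If $\int\phi^2=1$, then Jensen's inequality yields $\int\phi^2\log\phi^2\le\frac n2\log(C(n)\mathcal F)$. Therefore Perelman's $\mathcal W$-functional at any scale $\tau$ is at least
\[
\tau\mathcal F-\tfrac n2\log\big(4\pi C(n)\tau\mathcal F\big)-n\ \ge\ -Y(n).\qedhere
\]
\end{proof}

\subsection{A priori assumptions and linear estimates}

By \eqref{eq Bryant}, we can fix $\Lambda>\max\{2,q_+\}$ which is larger than the suprema of
\[
\psi|\nabla\psi|,\qquad(1+\psi^2)|\Rm|,\qquad\big((1+\psi^2)R\big)^{-1}
\]
over all $\cB_q$ with $q\in[q_-,q_+]$. Set $\sigma:=\psi^2+10\Lambda^2\ep^2$, which is comparable to $\vr^2$. Consider the conditions
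\begin{enumerate}[({A}1)]
\item $|\nabla u|\le\Lambda\ep$;
\item $R\ge\Lambda^{-1}\vr^{-2}$ and $|\Rm|\le\Lambda\vr^{-2}$;
\item $\cA\ge\eta R$;
\item $|\Rm_h|\le1/(8\sigma)$.
\end{enumerate}

\begin{Lemma}\label{lem strict}
Along a standard sequence, (A1)--(A4) hold with strict inequality at $(x_i,t_i)$ for all large $i$.
\end{Lemma}

\begin{proof}
For (A1) and (A2) this is the choice of $\Lambda$, and for (A3) it is Lemma \ref{lem AC}. The $k$-dimensional horizontal space at $x_i$ contains all the $\nabla z_j$. After rescaling, at least $k-1$ of these converge to orthonormal vectors tangent to the flat factor of the limit. Hence $\sigma|\Rm_h|(x_i,t_i)\to0$.
\end{proof}

\begin{Lemma}\label{lem interior}
Suppose that (A1) and (A2) hold on $M\times[-1,t_1]$, where $t_1\le0$. Then \eqref{est1} holds there, with constants independent of $t_1$, and
\begin{equation}\label{est3}
w\le C\ep^2\vr^{-2},\qquad|\nabla w|\le C\ep^2\vr^{-3},\qquad|N|\le C\ep\vr^{-3}.
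\end{equation}
\end{Lemma}

\begin{proof}
We have $|\nabla\vr|\le\Lambda$ by (A1), and $|\partial_t\vr^2|\le C$ by (A2). Fix $(x,t)$ and put $r=\vr(x,t)$. For a small $c>0$, the function $\vr$ is comparable to $r$ on
\[
\cP:=B_{g_t}(x,cr)\times\big([t-cr^2,t]\cap[-1,t_1]\big).
\]
Shi's local estimates now give the bounds on $\nabla^j\Rm$. If $\cP$ reaches $t=-1$, we use Lemma \ref{lem initial}(a) and the version of these estimates with bounds on the initial data \cite[Theorem 3.29]{MT07}. The same local estimates for the heat equation, together with \eqref{eq Lip}, give the bounds on $z$.

The Killing fields satisfy $|V_a|\le\vr$ and $\nabla^2V_a=\Rm*V_a$, so $|\nabla^jV_a|\le C_j\vr^{1-j}$ by interpolation. Since $2\psi^2=\sum|V_a|^2$ and $\partial_t\psi^2=-\sum\Ric(V_a,V_a)$, we obtain
\[
|\nabla^j\psi^2|\le C_j\vr^{2-j},\qquad|\nabla^j\partial_t\psi^2|\le C_j\vr^{-j}.
\]
If $\psi(x,t)\le\ep$, then $r$ is comparable to $\ep$. In this case the remaining claims follow from these bounds, \eqref{eq psi}, and (A2).

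If $\psi(x,t)\ge\ep$, then $\psi$ is comparable to $r$ on $\cP$, provided $c$ is small. By \eqref{eq u}, $u$ solves the linear equation $\Box u=-\langle\nabla\log\psi^2,\nabla u\rangle$, whose coefficients have bounded derivatives at scale $r$. Local estimates and (A1) give the bounds on $u$ in \eqref{est1}. Then \eqref{est3} follows from \eqref{eq u}.
\end{proof}

The next estimates are better than scale-invariant where $\vr\gg\ep$. This is what prevents errors from accumulating over the many scales between $\ep$ and $1$.

\begin{Lemma}\label{lem linear}
Suppose that (A1)--(A4) hold on $M\times[-1,t_1]$, where $t_1\le0$. Then \eqref{est2} holds there, with a constant independent of $t_1$.
\end{Lemma}

\begin{proof}
By \eqref{eq psi} and (A1), we have $\Box\sigma\le-2$ and $|\nabla\sigma|^2\le4\Lambda^2\ep^2\le\frac25\sigma$. For $\beta\in[\frac12,3]$ it follows that
\begin{equation}\label{eq barrier}
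\Box\sigma^{-\beta/2}\ge\frac\beta2\Big(2-\frac25\Big(\frac\beta2+1\Big)\Big)\sigma^{-\beta/2-1}\ge\frac\beta2\,\sigma^{-\beta/2-1}.
\end{equation}
We apply the maximum principle four times, each time with a large constant $B$. The initial bounds are supplied by Lemma \ref{lem initial}(a).

First let $S=\nabla^2z_j$. Its vertical part satisfies $|b|\le\min\{\Lambda\ep\psi^{-2},C\vr^{-1}\}\le C\ep\vr^{-2}$. By \eqref{eq S}, (A2), (A4), and Lemma \ref{lem interior},
\[
\Box|S|\le\frac{|S|}{4\sigma}+C\ep\sigma^{-2}.
\]
By \eqref{eq barrier} with $\beta=2$, the function $B\ep\sigma^{-1}$ is a supersolution of this inequality. Hence $|\nabla^2z|\le C\ep\vr^{-2}$.

Next, $|\Box G_{ij}|=2|\langle\nabla^2z_i,\nabla^2z_j\rangle|\le C\ep^2\sigma^{-2}$. Comparison with $B\ep^2\sigma^{-1}$ gives the bound on $G-I$.

Finally, since $p$ solves the Euclidean heat equation and $\Box z=0$,
\[
\Box v=-2w-\ep\sum_{i,j}\partial_i\partial_jp(z,t)\,(\dt_{ij}-G_{ij}).
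\]
Using \eqref{est3}, $|\nabla G|\le C\ep\vr^{-2}$, and $\vr\le C$, we find
\[
|\nabla\Box v|\le C\ep^2\sigma^{-3/2},\qquad|\Box v|\le C\ep^2\sigma^{-1}\le C\ep^2\sigma^{-5/4}.
\]
By \eqref{eq Bochner} and \eqref{eq barrier} with $\beta=1$, we get $|\nabla v|\le B\ep^2\sigma^{-1/2}$. With $\beta=\frac12$, we get $|v|\le C\ep^{3/2}+B\ep^2\sigma^{-1/4}\le C\ep^{3/2}$.
\end{proof}

\subsection{Blow-up limits}

\begin{Proposition}\label{prop blowup}
Let $\ep_i\to0$, and suppose that (A1)--(A4) hold on $M_{\ep_i}\times[-1,t_i]$, where $t_i\le0$. Then every sequence $(x_i,t_i)$ has a standard subsequence.
\end{Proposition}

\begin{proof}
The flows are uniformly $\kappa$-noncollapsed by Lemma \ref{lem initial}(c), and they satisfy \eqref{est1}, \eqref{est2}, and \eqref{est3}. So Hamilton's compactness theorem applies at the scale $\vr(x_i,t_i)$. The rescaled functions $z-z(x_i,t_i)$ and $\psi^2$, and the fields $V_a$, converge along with the metrics. We pass to subsequences freely.

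\medskip\noindent\textbf{Case 1: $\psi_i/\ep_i\to\infty$.}
Rescale by $\psi_i$. By (A1), $\psi/\psi_i\to1$ and $w\to0$ on balls of bounded radius. By \eqref{est2}, the components of $z$ converge to functions with orthonormal parallel gradients. So the limit is the product of a surface with $\bR^k$. The orbits lie in the level sets of $z$, so the curvature of this surface is $\lim\psi_i^2L=1$. Moreover, $|\nabla u|\le q_+\ep_i+C\ep_i^2/\psi_i$ at $(x_i,t_i)$. This is Definition \ref{def standard}(i).

\medskip
In the remaining cases $\psi_i/\ep_i$ is bounded. We rescale by $\ep_i$ and shift $t_i$ to $0$. By (A2), the limit is a complete flow with bounded curvature.

\medskip\noindent\textbf{Case 2: $(t_i+1)/\ep_i^2$ is bounded.}
Since $|\partial_t\psi^2|\le C$, the ratio $\psi(x_i,-1)/\ep_i$ is also bounded. By Lemma \ref{lem initial}(b), the limit flow starts from $\cB\times\bR^{k-1}$. By uniqueness \cite{ChZ06}, it is the product of the soliton flow with a static $\bR^{k-1}$. The limits of $z_2,\dots,z_k$ are caloric with bounded gradient, so they remain equal to the flat coordinates. This is Definition \ref{def standard}(ii) with $q=1$.

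\medskip\noindent\textbf{Case 3: $(t_i+1)/\ep_i^2\to\infty$.}
Now the limit is ancient. Put $\zeta_i=z(x_i,t_i)$ and $q=\lim|\nabla p(\zeta_i,t_i)|\le q_+$. We claim that $q\ge q_-$. If $|\zeta_i|\to\infty$, then $q=1$. Otherwise, $\psi_i=O(\ep_i)$ and the bound on $v$ give
\[
p(\zeta_i,t_i)=t_i/\ep_i+O(\ep_i^{1/2}).
\]
The left side is bounded and $t_i\le0$. Hence $t_i\to0$ and $P(\lim\zeta_i)\le0$, and the claim follows from \eqref{eq q}.

Rotate $\bR^k$ so that $\nabla p(\zeta_i,t_i)$ points along the first axis. We keep the same notation for the limit objects, now with $\ep=1$. The conditions (A1)--(A4), the estimates \eqref{est1} and \eqref{est3}, and the inequality \eqref{eq barrier} all pass to the limit. Since the second derivatives of $p$ are bounded, \eqref{est2} gives
\begin{equation}\label{eq limit}
|\nabla^2z|+|G-I|\le C\vr^{-2},\qquad|\nabla u-q\nabla z_1|\le C\vr^{-1}.
\end{equation}

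\medskip\noindent\textbf{Claim.} \emph{For $j\ge2$, the Hessian $S=\nabla^2z_j$ vanishes on the limit.}

\medskip
By \eqref{eq limit}, $|\langle\nabla z_j,\nabla u\rangle|\le C\vr^{-1}$. Together with $|b|\le|S|\le C\vr^{-2}$, this gives $|b|\le C\vr^{-3}$. So \eqref{eq S} now implies
\[
\Box|S|\le\frac{|S|}{4\sigma}+C\sigma^{-5/2}.
\]
For $B$ large, \eqref{eq barrier} with $\beta=3$ shows that $S_0:=|S|-B\sigma^{-3/2}$ satisfies $\Box S_0\le S_0/(4\sigma)$ where it is positive. By \eqref{eq barrier} with $\beta=1$, the quotient $Q:=S_0/\sigma^{-1/2}$ satisfies
\[
\Box Q\le-\langle\nabla\log\sigma,\nabla Q\rangle-\frac{Q}{4\sigma}\quad\text{on }\{Q>0\},\qquad Q\le C\vr^{-1}.
\]
Lemma \ref{lem Liouville} gives $Q\le0$, and therefore $|S|\le C\vr^{-3}$.

This decay is fast enough to compare $|S|$ with $R^{1+\alpha}$. Set $\tilde Q:=|S|/R^{1+\alpha}$. By (A2), $\tilde Q\le C\vr^{2\alpha-1}$. By \eqref{eq Lich}, (A3), and (A2), on $\{\tilde Q>0\}$ we have
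\[
\Box\tilde Q\le2(1+\alpha)\langle\nabla\log R,\nabla\tilde Q\rangle-\cA\tilde Q\le2(1+\alpha)\langle\nabla\log R,\nabla\tilde Q\rangle-\eta\Lambda^{-1}\vr^{-2}\tilde Q .
\]
The field $\nabla\log R$ is bounded by \eqref{est1} and (A2). Lemma \ref{lem Liouville} gives $\tilde Q=0$, which proves the claim.

\medskip
We next show that $\psi$ is unbounded on some time-slice. Suppose not. Since $|\partial_t\psi^2|\le C$, it is then bounded on compact time-intervals. By \eqref{eq psi} and the maximum principle, $\sup\psi^2(\cdot,t)\ge2|t|$. A bounded function on a complete manifold has almost critical points at which its value is close to its supremum. So there are points at which $\psi$ is arbitrarily large and $|\nabla u|$ is arbitrarily small. This contradicts \eqref{eq limit}, because $q>0$.

By the claim, $G_{ij}$ is constant in space and time for $i,j\ge2$. It equals $\dt_{ij}$, by \eqref{eq limit} and the unboundedness of $\psi$. Thus $z_2,\dots,z_k$ split the limit flow as $X^3\times\bR^{k-1}$. The flow $X$ is complete, ancient, nonflat, and $\kappa$-noncollapsed at all scales, and it has bounded curvature. On a slice where $\psi$ is unbounded, (A2) gives $\inf R=0$ and $R>0$. So $X$ is neither compact nor a quotient of the cylinder. By Theorem \ref{thm Brendle}, its slices are isometric to $\cB_{q'}$ for some $q'>0$.

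The Killing fields $V_a$ annihilate $z_2,\dots,z_k$, so they are Killing fields of $X$. They are not all zero, and they satisfy the commutation relations of the standard generators of $\mathfrak{so}(3)$. Hence $\psi$ is the warping function of $\cB_{q'}$. Comparing \eqref{eq Bryant} with \eqref{eq limit}, we get $q'=\lim_{\psi\to\infty}|\nabla u|=q$. This is Definition \ref{def standard}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm flow}]
By Lemmas \ref{lem initial}(b) and \ref{lem strict}, the conditions (A1)--(A4) hold strictly at $t=-1$ when $\ep$ is small. Let $t_\ep\le0$ be maximal such that the flow exists and satisfies them on $[-1,t_\ep)$. By (A2) the curvature is bounded on this interval. So the flow extends past $t_\ep$, and the conditions hold on $[-1,t_\ep]$.

Suppose that $t_{\ep_i}<0$ for some sequence $\ep_i\to0$. By maximality, one of the inequalities is an equality at some point $(x_i,t_{\ep_i})$. This contradicts Proposition \ref{prop blowup} and Lemma \ref{lem strict}. Hence $t_\ep=0$ for all small $\ep$. The theorem now follows from Lemmas \ref{lem initial}(c), \ref{lem interior}, and \ref{lem linear}, and from Proposition \ref{prop blowup}.
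\end{proof}

\section{Applications to time-slices}

\subsection{The final time-slice}

We keep the notation of \S3. The bound on $v$ in \eqref{est2} reads
\begin{equation}\label{eq radius}
\tfrac12\psi^2=\ep p(z,t)-t+O(\ep^{3/2})\qquad\text{on }M\times[-1,0].
\end{equation}
In particular, $z$ maps each slice almost into $\{\ep p-t\ge0\}$. The next lemma shows that it covers this region once.

\begin{Lemma}\label{lem sheet}
Let $\ep$ be small, let $t_0\in[-1,0]$, and let $U=\{\ep p(\cdot,t_0)-t_0>\ep^{5/4}\}\subset\bR^k$. Then $z(\cdot,t_0)$ induces a diffeomorphism from the orbit space of $z(\cdot,t_0)^{-1}(U)$ onto $U$, and this diffeomorphism is $(1+C\ep^{3/4})$-bi-Lipschitz on tangent spaces.
\end{Lemma}

\begin{proof}
Fix $\zeta\in U$. Since $\partial_tp$ is bounded, $\ep p(\zeta,t)-t$ is decreasing in $t$. So it exceeds $\ep^{5/4}$ for all $t\le t_0$. At any point with $z=\zeta$ and $t\le t_0$, \eqref{eq radius} gives $\psi^2\ge\ep^{5/4}$, and \eqref{est2} gives $|G-I|\le C\ep^{3/4}$. Thus, for every $t\le t_0$, the map induced by $z(\cdot,t)$ on the orbit space is a local diffeomorphism at each preimage of $\zeta$. Since $M$ is compact, the number of preimages is independent of $t$. At $t=-1$ it is one.
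\end{proof}

Let $\Omega_s:=\{P\ge s\}$. For small $|s|$ this is a compact connected domain with smooth boundary, and we write $d_s$ for its path metric.

\begin{Proposition}\label{prop limit}
As $\ep\to0$, the following hold.
\begin{enumerate}[(a)]
\item $(M_\ep,g_0)\to(\Omega_0,d_0)$ in the Gromov--Hausdorff sense.
\item $\min R_{g_0}\to\infty$ and $|M_\ep|_{g_0}\to0$.
\item $\limsup_{\ep\to0}\sup_{x,y}D_\tau(x,y)\le\diam_{\bR^k}\Omega_0+C(n)\sqrt\tau$ for every $\tau\in(0,1]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By \eqref{eq radius}, at $t=0$ we have $\psi\le C\sqrt\ep$ and $P(z)\ge-C\sqrt\ep$. In particular $R\ge C^{-1}\vr^{-2}\ge C^{-1}\ep^{-1}$ at that time.

(a) We work at $t=0$. Fix $\dt>0$ so small that $|\nabla P|\ge q_-$ on $\{P\le\dt\}$, and let $M^\dt:=z^{-1}(\Omega_\dt)$. For small $\ep$, we have $z(M)\subset\Omega_{-\dt}$, and $z(M^\dt)=\Omega_\dt$ by Lemma \ref{lem sheet}. Paths in $M$ project to paths in $\Omega_{-\dt}$ that are no longer, by \eqref{eq Lip}. Paths in $\Omega_\dt$ lift horizontally, by Lemma \ref{lem sheet}. Therefore, for $x,y\in M^\dt$,
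\begin{equation}\label{eq dist}
d_{-\dt}(z(x),z(y))\le d_{g_0}(x,y)\le(1+o(1))\,d_\dt(z(x),z(y))+C\sqrt\ep .
\end{equation}

It remains to show that $M^\dt$ is almost dense in $M$. By \eqref{est2}, we can fix $K$ so large that
\[
|\nabla u|\ge\tfrac12q_-\ep\qquad\text{on }\{\psi\ge K\ep\}\setminus M^\dt .
\]
By Theorem \ref{thm flow} and Definition \ref{def standard}(ii), every point with $\psi<K\ep$ lies within distance $C\ep$ of a point with $\psi\ge K\ep$. Starting from the latter point, follow the gradient flow of $u=\psi^2/2$ at unit speed. Along this curve $\psi$ increases, and $u$ grows at rate at least $q_-\ep/2$ until $M^\dt$ is reached. Since $u=\ep P(z)+O(\ep^{3/2})$, the curve reaches $M^\dt$ within length $4\dt/q_-$. So $M^\dt$ is $(C\dt+o(1))$-dense.

Since $0$ is a regular value of $P$, the metrics $d_{\pm\dt}$ differ from $d_0$ on $\Omega_\dt$ by an amount that tends to zero with $\dt$, and $\Omega_\dt$ becomes dense in $(\Omega_0,d_0)$. Letting $\ep\to0$ and then $\dt\to0$ in \eqref{eq dist} proves (a).

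(c) Let $B\subset\bR^k$ be a fixed ball containing the $(3\sqrt{H_n}+1)$-neighborhood of $\Omega_0$, and fix $\tau\in(0,1]$. By Lemma \ref{lem sheet} and \eqref{eq radius}, the region $W:=z(\cdot,-\tau)^{-1}(B)$ is, as $\ep\to0$, $(1+o(1))$-bi-Lipschitz to the product of $B$ with a sphere of radius $\sqrt{2\tau}$.

For $x\in M$, choose $x'$ as in \eqref{eq center}. Since $z(x,0)=\int z\,d\nu_{x,0;-\tau}$, \eqref{eq Lip} gives $|z(x',-\tau)-z(x,0)|\le\sqrt{H_n\tau}$. In particular $x'\in W$. Choosing $y'$ for $y$ in the same way, we get
\[
D_\tau(x,y)\le2\sqrt{H_n\tau}+d_{g_{-\tau}}(x',y')\le\diam_{\bR^k}\Omega_0+4\sqrt{H_n\tau}+\pi\sqrt{2\tau}+o(1).
\]

(b) Only the volume bound remains. By \eqref{eq center}, at least half of the mass of $\nu_{x,0;-\tau}$ lies in the ball of radius $\sqrt{2H_n\tau}$ about $x'$, and this ball is contained in $W$. The density of the measure $\int_M\nu_{x,0;-\tau}\,dg_0(x)$ solves the conjugate heat equation with final value $1$. Since $R>0$, it is at most $1$. Hence
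\[
\tfrac12|M|_{g_0}\le|W|_{g_{-\tau}}=8\pi\tau|B|+o(1).
\]
Let $\ep\to0$ and then $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
By parabolic rescaling we may assume $T=1$. We first approximate $\Omega$ by domains of the form $\{P\ge0\}$.

Choose a smooth, radially nonincreasing function $\bar p_0$, equal to $-|\zeta|$ outside a ball, such that $\bar P:=e^\Delta\bar p_0$ is positive at the origin. By the strong maximum principle on half-spaces, the radial derivative of $\bar P$ is negative away from the origin. So $\{\bar P\ge0\}$ is a round ball. By the disc theorem \cite{Pal60}, there is a compactly supported diffeomorphism $\Psi$ of $\bR^k$ taking $\Omega$ to this ball. The function $P_*:=\bar P\circ\Psi$ satisfies
\[
\{P_*\ge0\}=\Omega,\qquad\inf_{\{P_*\le0\}}|\nabla P_*|>0,\qquad P_*-\bar P\in C^\infty_c(\bR^k).
\]

Every function in $C_c^\infty(\bR^k)$ is a limit, in the uniform $C^1$ norm, of functions $e^\Delta\phi$ with $\phi\in C_c^\infty(\bR^k)$. Indeed, cutting off its Fourier transform produces a nearby function of the form $e^\Delta\phi$ with $\phi$ a Schwartz function, and we may then cut off $\phi$. Hence there are $\phi_j\in C^\infty_c(\bR^k)$ such that $P_j:=e^\Delta(\bar p_0+\phi_j)\to P_*$ in this norm.

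For large $j$, the caloric function with initial value $\bar p_0+\phi_j$ is admissible. Moreover, $\{P_j\ge0\}$ is the image of $\Omega$ under a diffeomorphism which tends to the identity in $C^1$. So these domains converge to $\Omega$, both as subsets of $\bR^k$ and with their path metrics. For each $j$, choose $\ep_j$ so small that Theorem \ref{thm flow} applies and the conclusions of Proposition \ref{prop limit}, with $\tau=1/j$, hold up to an error $1/j$ (and $\min R_{g_0}\ge j$). These flows satisfy (a)--(c). They also satisfy (d), because $D_\tau$ is nonincreasing in $\tau$.
\end{proof}

\subsection{Trees and simply connected manifolds}

For Theorem \ref{thm universal}(ii) we use two classical flexibility results.

\begin{Theorem}[Ferry-Okun \cite{FO95}, building on Walsh \cite{Wal75}]\label{thm FO}
Every closed simply connected Riemannian manifold is a Gromov--Hausdorff limit of Riemannian metrics on $\bS^3$.
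\end{Theorem}

\begin{Theorem}[Nash \cite{Nas54}, Kuiper \cite{Kui55}]\label{thm NK}
A strictly short smooth embedding of a compact Riemannian $d$-manifold into $\bR^k$, where $k>d$, can be uniformly approximated by isometric embeddings of class $C^1$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm universal}]
By Theorem \ref{thm main} and a diagonal argument, it suffices to find smoothly embedded closed $k$-balls $\Omega^i\subset\bR^k$ with $(\Omega^i,d_{\Omega^i})\to X$ and $\diam_{\bR^k}\Omega^i\to0$.

(i) A finite metric tree can be embedded in an arbitrarily small disc in $\bR^2\subset\bR^k$, so that each edge is a smooth arc of the prescribed length and the edges leave each vertex in distinct directions. Thin neighborhoods of this tree in $\bR^k$, with smoothed boundary, are closed $k$-balls. Their path metrics converge to $X$ as the width tends to zero.

(ii) Now $k\ge4$. Apply Theorem \ref{thm FO}, and remove a small geodesic ball from $\bS^3$. This shows that $X$ is a limit of Riemannian metrics on the closed $3$-ball. By Theorem \ref{thm NK}, each of these Riemannian balls has a $C^1$ isometric embedding into an arbitrarily small ball of $\bR^k$. A smooth $C^1$-approximation of this map is an embedding whose induced metric is arbitrarily close to the given one. Thin tubular neighborhoods of its image, with rounded corners, are closed $k$-balls. Their path metrics converge to that of the image as the width tends to zero.
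\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), apply Theorem \ref{thm universal} to the star with $j$ edges of length $1$. For each $j$ we obtain a final slice of diameter at most $3$ which contains $j$ points at mutual distance at least $1$. No subsequence of these slices can converge. For (b), apply Theorem \ref{thm universal} to an interval of length $j$ and take a diagonal sequence. For (c), apply it to a round $n$-sphere of sufficiently large radius.
\end{proof}

\begin{thebibliography}{Bam20b}

\bibitem[AC05]{AC05} Anderson, Greg; Chow, Bennett. \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}. Calc. Var. Partial Differential Equations 23 (2005), 1--12.

\bibitem[ACK12]{ACK12} Angenent, Sigurd; Caputo, M. Cristina; Knopf, Dan. \emph{Minimally invasive surgery for Ricci flow singularities}. J. Reine Angew. Math. 672 (2012), 39--87.

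\bibitem[AIK15]{AIK15} Angenent, Sigurd; Isenberg, James; Knopf, Dan. \emph{Degenerate neckpinches in Ricci flow}. J. Reine Angew. Math. 709 (2015), 81--117.

\bibitem[Bam18]{Bam18} Bamler, Richard H. \emph{Convergence of Ricci flows with bounded scalar curvature}. Ann. of Math. 188 (2018), 753--831.

\bibitem[Bam20a]{Bam20a} Bamler, Richard H. \emph{Entropy and heat kernel bounds on a Ricci flow background}. arXiv:2008.07093.

\bibitem[Bam20b]{Bam20b} Bamler, Richard H. \emph{Structure theory of non-collapsed limits of Ricci flows}. arXiv:2009.03243.

\bibitem[Bam23]{Bam23} Bamler, Richard H. \emph{Compactness theory of the space of super Ricci flows}. Invent. Math. 233 (2023), 1121--1277.

\bibitem[BZ17]{BZ17} Bamler, Richard H.; Zhang, Qi S. \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}. Adv. Math. 319 (2017), 396--450.

\bibitem[Bre13]{Bre13} Brendle, Simon. \emph{Rotational symmetry of self-similar solutions to the Ricci flow}. Invent. Math. 194 (2013), 731--764.

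\bibitem[Bre20]{Bre20} Brendle, Simon. \emph{Ancient solutions to the Ricci flow in dimension 3}. Acta Math. 225 (2020), 1--102.

\bibitem[Bry05]{Bry05} Bryant, Robert L. \emph{Ricci flow solitons in dimension three with SO(3)-symmetries}. Notes, Duke University (2005).

\bibitem[CZ26]{CZ26} Chan, Pak-Yeung; Zhang, Yongjia. \emph{Rigidity and gap theorems for Ricci shrinkers}. arXiv:2605.08884.

\bibitem[CC97]{CC97} Cheeger, Jeff; Colding, Tobias H. \emph{On the structure of spaces with Ricci curvature bounded below. I}. J. Differential Geom. 46 (1997), 406--480.

\bibitem[Che09]{Che09} Chen, Bing-Long. \emph{Strong uniqueness of the Ricci flow}. J. Differential Geom. 82 (2009), 363--382.

\bibitem[ChZ06]{ChZ06} Chen, Bing-Long; Zhu, Xi-Ping. \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}. J. Differential Geom. 74 (2006), 119--154.

\bibitem[CW20]{CW20} Chen, Xiuxiong; Wang, Bing. \emph{Space of Ricci flows (II)---Part B: Weak compactness of the flows}. J. Differential Geom. 116 (2020), 1--123.

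\bibitem[Col97]{Col97} Colding, Tobias H. \emph{Ricci curvature and volume convergence}. Ann. of Math. 145 (1997), 477--501.

\bibitem[FL25a]{FL25a} Fang, Hanbing; Li, Yu. \emph{On the structure of noncollapsed Ricci flow limit spaces}. arXiv:2510.12398.

\bibitem[FL25b]{FL25b} Fang, Hanbing; Li, Yu. \emph{Singular sets in noncollapsed Ricci flow limit spaces}. arXiv:2510.26317.

\bibitem[FO95]{FO95} Ferry, Steven C.; Okun, Boris L. \emph{Approximating topological metrics by Riemannian metrics}. Proc. Amer. Math. Soc. 123 (1995), 1865--1872.

\bibitem[Kui55]{Kui55} Kuiper, Nicolaas H. \emph{On $C^1$-isometric imbeddings. I, II}. Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem[LLW21]{LLW21} Li, Haozhao; Li, Yu; Wang, Bing. \emph{On the structure of Ricci shrinkers}. J. Funct. Anal. 280 (2021), 108955.

\bibitem[Li26]{Li26} Li, Yu. \emph{Gromov-Hausdorff convergence of time-slices of singular Ricci flows in dimension three}. arXiv:2606.13301.

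\bibitem[LW20]{LW20} Li, Yu; Wang, Bing. \emph{Heat kernel on Ricci shrinkers}. Calc. Var. Partial Differential Equations 59 (2020), Paper No. 194.

\bibitem[LZ26]{LZ26} Li, Yu; Zhang, Junsheng. \emph{Gromov-Hausdorff limits of noncollapsed K\"ahler-Ricci flows and the geometry of Ricci shrinkers}. arXiv:2607.25644.

\bibitem[MS73]{MS73} Michael, James H.; Simon, Leon. \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\bR^n$}. Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem[MT07]{MT07} Morgan, John; Tian, Gang. \emph{Ricci flow and the Poincar\'e conjecture}. Clay Mathematics Monographs 3, Amer. Math. Soc. (2007).

\bibitem[Nas54]{Nas54} Nash, John. \emph{$C^1$ isometric imbeddings}. Ann. of Math. 60 (1954), 383--396.

\bibitem[Pal60]{Pal60} Palais, Richard S. \emph{Extending diffeomorphisms}. Proc. Amer. Math. Soc. 11 (1960), 274--277.

\bibitem[Per02]{Per02} Perelman, Grisha. \emph{The entropy formula for the Ricci flow and its geometric applications}. arXiv:math/0211159.

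\bibitem[Wal75]{Wal75} Walsh, John J. \emph{Monotone and open mappings on manifolds. I}. Trans. Amer. Math. Soc. 209 (1975), 419--432.

\bibitem[WZ26]{WZ26} Wang, Ganqi; Zhang, Yongjia. \emph{A gap theorem for metric solitons and its applications}. arXiv:2608.19565.

\bibitem[WW25]{WW25} Wang, Jie; Wang, Youde. \emph{Rigidity and $\ep$-regularity theorems of Ricci shrinkers}. Calc. Var. Partial Differential Equations 64 (2025), Paper No. 42.

\end{thebibliography}

\end{document}
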